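\documentclass[a4paper,oneside]{article}
\usepackage[scale=0.75,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Zl}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\cd}{\mathsf{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Law}{\mathcal{L}}
\newcommand{\HypO}{$(\mathbf{H}_\Omega)$}
\DeclareMathOperator{\LE}{LE}
\DeclareMathOperator{\Cp}{cap}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Universality of Three-Dimensional Loop-Erased Random Walk\\ on Voronoi Meshes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The diagonal Hodge operator of a Voronoi mesh defines a random walk on its vertices. We prove that, in three dimensions, the loop erasure of this walk converges as a curve when the mesh size tends to zero, and that the limit does not depend on the meshes. It is therefore the limit found by Kozma on the dyadic cubic lattices. No shape regularity, quasi-uniformity, degree bound or periodicity is assumed, and the weights may carry any uniformly small relative perturbation. A discrete Poincar\'e--Sobolev inequality and a commutator estimate give Green function bounds on all Voronoi meshes at once, so that any two meshes can be glued and exchanged piece by piece. We deduce quenched convergence on Poisson--Voronoi meshes and the covariance of the limit under M\"obius maps.
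\end{abstract}

\section{Introduction}

Compatible discretizations of diffusion problems use a primal and a dual mesh. The gradient and the divergence are discretized exactly. The only approximation lies in a discrete Hodge operator, which turns differences along primal edges into fluxes across dual faces. Bonelle and Ern~\cite{BE} analyze such schemes with two tools: discrete Poincar\'e inequalities, for stability, and commutators between the Hodge operator and the de Rham maps, for consistency. On a Voronoi mesh, the Hodge operator can be taken diagonal and positive, and it then defines a random walk. We apply the two tools to a question about this walk.

The loop-erased random walk (LERW) of Lawler~\cite{La} is obtained by erasing the loops of a random walk in the order in which they close. It is also the law of a branch of the uniform spanning tree. Its scaling limit is expected to be universal, that is, independent of the underlying graph. Convergence of the walk to Brownian motion does not imply this directly, since loop erasure is not a continuous operation on paths.

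In the plane, the limit was identified in~\cite{LSW}, and universality was proved in~\cite{YY}. In three dimensions, Kozma~\cite{Ko} proved convergence in the Hausdorff metric along the lattices $2^{-n}\Zl^3$, with a limit invariant under dilations and rotations. He also proved that two graphs have the same limit if they admit an \emph{isotropic interpolation}. This is a family of hybrid graphs with bounded geometry and a polynomial rate of convergence of harmonic measure, and it has to be constructed for the pair of graphs at hand. Sapozhnikov and Shiraishi~\cite{SS} showed that the limit is a simple curve, and Li and Shiraishi~\cite{LS} obtained convergence in the natural parametrization, both on the cubic lattice. For irregular graphs, Bou-Rabee and Gwynne~\cite{BG} proved convergence of the walk itself on orthogonal tilings, which include Voronoi meshes, under a mild non-degeneracy condition. The first open problem of their paper asks what happens to LERW, among other models, on these tilings in dimension $d\ge3$. Voronoi networks also appear in the recent work of Cai and Ding~\cite{CD} on a different model, the critical loop soup clusters.

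In the present work, we answer this question for LERW on all Voronoi meshes of $\R^3$ (Theorem~\ref{th:main}). The only geometric assumption is that the largest cell shrinks to zero. To our knowledge, this has not been proved before, even for the homogeneous Poisson--Voronoi mesh. The Hodge operator only needs to be asymptotically consistent, and this freedom yields the M\"obius covariance of the limit (Theorem~\ref{th:mob}). The proofs do not use Kozma's theorem, which only serves to name the limit. Another possible route to such symmetries is to characterize the limit by its loop soup decomposition~\cite{SS}; we do not use it, and our claim of novelty concerns Theorem~\ref{th:main}.

Several ideas are borrowed. Comparing two graphs through hybrids is Kozma's strategy~\cite{Ko}. The control of quasi-loops goes back to Schramm~\cite{Sc} and, in three dimensions, to~\cite{Ko,SS}. The symmetry argument in Lemma~\ref{le:return} is due to Lyons, Peres and Schramm~\cite{LPS}. The identity in law in Lemma~\ref{le:partial} is due to Cao~\cite{Ca}. The estimates of Section~\ref{se:an} are adaptations of standard ones~\cite{EGH,St}. Two points make the argument work without mesh regularity. First, a hybrid of two Voronoi meshes is again a Voronoi mesh, so it satisfies the same stability and consistency estimates. Second, we replace the usual analysis of cut points by a comparison between the capacity of the erased path and the loops attached to it. This gives a capacity of order $r/\log(1/r)$ at scale $r$, which is just enough for Wiener's series to diverge.

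This paper is organized as follows. Section~\ref{se:set} gives the setting and the main results. Section~\ref{se:an} contains the estimates on the network. In Section~\ref{se:trace}, we show that the LERW is nearly determined by the visits of the walk to the complement of an array of small cubes. In Section~\ref{se:univ}, we change the mesh inside these cubes and prove universality. Section~\ref{se:mob} treats M\"obius maps. Throughout, $\Omega\subset\R^3$ is a bounded domain, $a\in\Omega$, and balls $B(z,r)$ are open. We assume that there are $c_\Omega,r_\Omega>0$ such that $B(\xi,r)\setminus\Omega$ contains a ball of radius $c_\Omega r$ for all $\xi\in\partial\Omega$ and $r\le r_\Omega$. This assumption, denoted \HypO, holds for Lipschitz domains.

\section{Discrete setting and main results}\label{se:set}

\subsection{Meshes and Hodge operators}

A \emph{mesh of size $\eps$} is a locally finite set $S\subset\R^3$ such that every point of $\R^3$ is at distance at most $\eps$ from $S$. Let $V_x$ be the closed Voronoi cell of $x\in S$. We set $m(x)=|V_x|$ and $m(E)=\sum_{x\in E}m(x)$. Two vertices form an edge $e=xy$ if the face $F_e=V_x\cap V_y$ has positive area. Then $|e|:=|x-y|\le2\eps$. A \emph{Hodge operator of defect $\theta\in[0,\frac12]$} is a family of weights
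\begin{equation}\label{eq:hodge}
\cd(x,y)=(1+\theta_{xy})\frac{|F_e|}{|e|},\qquad \theta_{xy}=\theta_{yx},\quad|\theta_{xy}|\le\theta .
\end{equation}
A \emph{network} is a mesh together with such weights. We write $\cd(x)=\sum_y\cd(x,y)$.

Orient each edge arbitrarily and set
\[
\mu(e)=\cd(x,y)|e|^2,\qquad \nabla u(e)=\frac{u(y)-u(x)}{|e|},\qquad \bar u(e)=\frac{u(x)+u(y)}2,\qquad
\En(u,v)=\sum_e\mu\,\nabla u\,\nabla v .
\]
The norms $\|\cdot\|_p$ refer to $m$ on vertices and to $\mu$ on edges. The cell $V_x$ is the union of pyramids with apex $x$, base $F_e$ and height $|e|/2$. Hence $\sum_{e\ni x}|F_e||e|=6m(x)$, and
\begin{equation}\label{eq:pyr}
\sum_{e\ni x}\mu(e)\le9m(x).
\end{equation}
In particular, $\|\bar u\|_p\le C\|u\|_p$. The letters $c,C$ denote positive universal constants, and $C_\Omega$ may also depend on $\Omega$. A function $u$ is \emph{harmonic} at $x$ if $\sum_y\cd(x,y)(u(y)-u(x))=0$.

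\subsection{Random walk and loop erasure}

The walk $X$ has transition probabilities $P(x,y)=\cd(x,y)/\cd(x)$. Its Green function $g(x,y)$ is the expected number of visits to $y$ starting from $x$, divided by $\cd(y)$. It is symmetric.

The loop erasure $\lambda=\LE(\omega)=(\lambda_0,\dots,\lambda_N)$ of a finite path $\omega$ starts at $\omega_0$, and $\lambda_{i+1}$ is the vertex that follows the last visit of $\omega$ to $\lambda_i$. The path $\omega$ splits uniquely into loops $\ell_0,\dots,\ell_N$ joined by the steps of $\lambda$, where $\ell_i$ is based at $\lambda_i$ and avoids $\lambda_0,\dots,\lambda_{i-1}$. We use the following standard facts; see~\cite[Chapter~9]{LL}.
\begin{itemize}
\item[(L1)] If the time $t$ belongs to $\ell_i$, then $\LE(\omega[0,t])$ consists of $\lambda_0,\dots,\lambda_i$ followed by vertices of $\ell_i$. For any $t$, if $\omega$ visits none of the first $k$ vertices of $\LE(\omega[0,t])$ from time $t$ on, then the first $k+1$ vertices of that path form an initial segment of $\LE(\omega)$.
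\item[(L2)] Let $\omega$ be a Markov chain stopped when it leaves a finite set $U$. Given $\lambda$, the loops $\ell_i$, $i<N$, are independent. The loop $\ell_i$ has the law of the chain started at $\lambda_i$ and run up to its last visit to $\lambda_i$ before it leaves $U\setminus\{\lambda_0,\dots,\lambda_{i-1}\}$.
\item[(L3)] Let $P\ge0$ be a matrix whose restriction $P_U$ to $U$ has spectral radius less than one, and put $\Delta(U)=\det(I-P_U)$. Let $P(\omega)$ be the product of the entries along $\omega$. The total weight of the loops in $U$ based at $v$ is $\Delta(U\setminus\{v\})/\Delta(U)$. Hence, for paths stopped on leaving $U$,
\begin{equation}\label{eq:det}
\Delta(U)\sum_{\omega:\,\LE(\omega)=\gamma}P(\omega)=P(\gamma)\,\Delta(U\setminus\gamma).
\end{equation}
\end{itemize}

The \emph{LERW in $\Omega$ from $x$} is the loop erasure of $X$, started at $x$ and stopped at its first vertex outside $\Omega$. We view it as a polygonal curve. Curves $\gamma:[0,1]\to\R^3$ are taken modulo increasing reparametrization, with the distance $d(\gamma,\gamma')=\inf_\phi\sup_t|\gamma(t)-\gamma'(\phi(t))|$. This space is complete and separable~\cite{AB}. So is the space of its probability measures, with the Prokhorov distance $d_{\rm P}$.

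\subsection{Main results}

\begin{theorem}[Universality]\label{th:main}
Assume \HypO. There is a probability measure $\Law_{\Omega,a}$ on curves with the following property. For every sequence of networks with sizes $\eps_n\to0$ and defects $\theta_n\to0$, and all vertices $x_n\to a$, the LERW in $\Omega$ from $x_n$ converges in law to $\Law_{\Omega,a}$.
\end{theorem}

For $S=\eps\Zl^3$ and $\theta=0$, the walk is the simple random walk. So $\Law_{\Omega,a}$ is Kozma's limit whenever the latter is defined.

\begin{corollary}[Random meshes]
Let $\nu$ be a locally finite measure on $\R^3$ that charges every ball. Let $S_n$ be Poisson processes of intensity $n\nu$, with the weights $|F_e|/|e|$. Almost surely, the law of the LERW in $\Omega$ from a vertex nearest to $a$ converges to $\Law_{\Omega,a}$.
\end{corollary}

\begin{proof}
Fix an open cube containing $\overline\Omega$. By the Borel--Cantelli lemma, the largest distance $\eps_n$ from a point of the cube to $S_n$ tends to zero almost surely. Adding the points of $\eps_n\Zl^3$ outside the cube gives a mesh of size $O(\eps_n)$. For large $n$, this does not change the cells of the vertices in $\Omega$.
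\end{proof}

\begin{theorem}[M\"obius covariance]\label{th:mob}
Assume \HypO. Let $\varphi$ be a M\"obius map that is finite on $\overline\Omega$, with dilation factor $|\varphi'|$. For every bounded continuous function $f$ on curves,
\[
\int f\,d\Law_{\varphi(\Omega),\varphi(a)}=\int f(\varphi\circ\gamma)\left(\frac{|\varphi'(\gamma(1))|}{|\varphi'(a)|}\right)^{1/2}d\Law_{\Omega,a}(\gamma).
\]
\end{theorem}

\section{Estimates on the network}\label{se:an}

\subsection{Stability and consistency}

\begin{lemma}[Poincar\'e--Sobolev inequality]\label{le:sob}
Every finitely supported $u$ satisfies $\|u\|_6^2\le C\En(u,u)$. The walk is transient, and for every vertex $x$ and finite set $E\subset S$,
\begin{equation}\label{eq:gp}
\sum_{y\in E}m(y)g(x,y)^p\le C\,m(E)^{1-p/3},\qquad p=1,2.
\end{equation}
\end{lemma}

\begin{proof}
The function equal to $v(x)$ on each $V_x$ has total variation $\sum_e|F_e||e||\nabla v|\le2\|\nabla v\|_1$. The Sobolev inequality for functions of bounded variation gives $\|v\|_{3/2}\le C\|\nabla v\|_1$. For $v=u^4$, the Cauchy--Schwarz inequality and \eqref{eq:pyr} give $\|u\|_6^4\le C\|\nabla u\|_2\|u\|_6^3$.

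Let $g_U$ be the Green function of the walk killed outside a finite set $U$, and let $u=\min(g_U(x,\cdot),t)$. Then $\En(u,u)\le\En(g_U(x,\cdot),u)=u(x)\le t$. Hence $m\{g_U(x,\cdot)\ge t\}\le Ct^{-3}$. Letting $U$ increase to $S$ shows that $g$ is finite and that $m\{g(x,\cdot)>t\}\le Ct^{-3}$. Integration in $t$ gives \eqref{eq:gp}.
\end{proof}

For a smooth function $U$ on $\R^3$ and an edge $e=xy$ with unit vector $n_e$, define the commutator
\[
\Phi_U(e)=\frac1{\cd(x,y)|e|}\Big(\cd(x,y)\big(U(y)-U(x)\big)-\int_{F_e}\partial_{n_e}U\Big).
\]
It compares the Hodge operator applied to the exact differences of $U$ with the exact fluxes of $U$.

\begin{lemma}[Consistency]\label{le:com}
We have $|\Phi_U(e)|\le C(\eps|D^2U|_\infty+\theta|DU|_\infty)$, with suprema taken over the $\eps$-neighborhood of $e$. If $v$ is finitely supported or $U$ is compactly supported, then
\begin{equation}\label{eq:com}
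\En(U,v)+\sum_xv(x)\int_{V_x}\Delta U=\sum_e\mu\,\Phi_U\nabla v.
\end{equation}
\end{lemma}

\begin{proof}
The edge $e$ is normal to $F_e$, so the divergence theorem on each cell gives \eqref{eq:com}. The quotient $(U(y)-U(x))/|e|$ equals $\partial_{n_e}U$ at a point of the segment $e$, and this point is within $\eps$ of every point of $F_e$. The bound follows from \eqref{eq:hodge}.
\end{proof}

\subsection{The Green function}

\begin{lemma}[Local bound]\label{le:loc}
Let $r\ge4\eps$. Suppose that $\En(w,v)=\sum_e\mu\Phi\nabla v$ for all $v$ supported in $B(z,3r)$, where $|\Phi|\le K$ on the edges with an end in this ball. Then
\[
\max_{B(z,r)}w^2+\frac1r\sum_{e\subset B(z,r)}\mu\,(\nabla w)^2\le C\Big(r^{-3}\sum_{B(z,4r)}m\,w^2+r^2K^2\Big).
\]
\end{lemma}

\begin{proof}
Rescale so that $r=1$, and let $N^2$ be the bracket on the right. Let $\chi$ be a Lipschitz cutoff equal to $1$ on $B(z,2)$ and to $0$ outside $B(z,3)$. On an edge $xy$,
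\[
(\nabla(\chi w))^2=\nabla w\,\nabla(\chi^2w)+w(x)w(y)(\nabla\chi)^2 .
\]
Testing with $\chi^2w$ and using \eqref{eq:pyr} gives $\|\nabla(\chi w)\|_2^2\le CN\|\nabla(\chi w)\|_2+CN^2$. By Lemma~\ref{le:sob}, both $\|\nabla w\|_2$ and $\|w\|_6$, restricted to $B(z,2)$, are at most $CN$.

Let $\zeta$ be a cutoff equal to $1$ on $B(z,1)$ and to $0$ outside $B(z,3/2)$. The product rule $\nabla(fv)=\bar f\nabla v+\bar v\nabla f$ gives, for all $v$,
\[
\En(\zeta w,v)=\sum_e\mu\,(\Phi_1\nabla v+\Phi_0\bar v),\qquad \Phi_1=\Phi\bar\zeta+\bar w\nabla\zeta,\quad\Phi_0=(\Phi-\nabla w)\nabla\zeta .
\]
Here $\|\Phi_1\|_6+\|\Phi_0\|_2\le CN$. For $k\ge0$, take $v=(\zeta w-k)_+$ and put $M(k)=m\{\zeta w>k\}$. The edges meeting the support of $v$ have $\mu$-measure at most $9M(k)$. H\"older's inequality and Lemma~\ref{le:sob} give
\[
\|\nabla v\|_2^2\le\En(\zeta w,v)\le CN\,M(k)^{1/3}\|\nabla v\|_2 .
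\]
Thus $M(k')\le(CN/(k'-k))^6M(k)^2$ for $k'>k$. Since $M(0)\le C$, iteration along the levels $C'N(1-2^{-j})$, with $C'$ large, gives $M(C'N)=0$. The same argument applies to $-w$.
\end{proof}

\begin{lemma}[Compactness]\label{le:comp}
Consider networks with $\eps_n,\theta_n\to0$. Let $u_n$ be harmonic at the vertices in an open set $O$, and locally uniformly bounded there. A subsequence converges locally uniformly in $O$ to a harmonic function $u$. Along it, $\En(u_n,\zeta)\to-\int_Ou\Delta\zeta$ for every $\zeta\in C_c^\infty(\R^3)$ whose gradient is supported in $O$.
\end{lemma}

\begin{proof}
By Lemma~\ref{le:loc}, the energies of $u_n$ are locally bounded. The piecewise constant extensions are therefore locally bounded in $BV\cap L^\infty$, and a subsequence converges in $L^2_{\rm loc}(O)$ to some $u$. Lemma~\ref{le:com} with $U=\zeta$ and $v=u_n$ gives the last assertion. If $\zeta\in C_c^\infty(O)$, then $\En(u_n,\zeta)=0$, so $u$ is harmonic by Weyl's lemma. Finally, $w=u_n-u$ satisfies the hypothesis of Lemma~\ref{le:loc} locally in $O$, with $\Phi=-\Phi_u\to0$. This gives uniform convergence.
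\end{proof}

\begin{proposition}\label{pr:green}
As $\eps/|x-y|\to0$ and $\theta\to0$, we have $4\pi|x-y|\,g(x,y)\to1$, uniformly over all networks. In particular, there are universal constants $C_0$ and $\theta_0>0$ such that, for $\theta\le\theta_0$,
\begin{equation}\label{eq:green}
\frac1{8\pi|x-y|}\le g(x,y)\le\frac1{2\pi|x-y|}\qquad\text{whenever }|x-y|\ge C_0\eps .
\end{equation}
\end{proposition}

\begin{proof}
Lemma~\ref{le:loc} around $y$, with $r=|x-y|/5$, and \eqref{eq:gp} with $p=2$ give $g(x,y)\le C/|x-y|$ for $|x-y|\ge20\eps$. Now take any sequence as in the statement, rescaled so that $x=0$ and $|y|=1$. By Lemma~\ref{le:comp}, a subsequence of $g(0,\cdot)$ converges to a function $u$ that is harmonic in $\R^3\setminus\{0\}$, with $0\le u(z)\le C/|z|$. By the theorems of B\^ocher and Liouville, $u(z)=b/|z|$. If $\zeta=1$ near $0$, then $\En(g(0,\cdot),\zeta)=1$, and Lemma~\ref{le:comp} gives $4\pi b=1$.
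\end{proof}

\subsection{Hitting estimates}

From now on, $\theta\le\theta_0$. We call a length \emph{large} if it is at least $M_0\eps$, where $M_0$ is a universal constant. It is chosen so that \eqref{eq:green} applies to each of the finitely many fixed fractions of a large length that occur below.

For a finite set $K\subset S$, let $e_K(v)=\cd(v)\Prob^v(X\text{ never returns to }K)$ for $v\in K$, and let $\Cp K=\sum_{v\in K}e_K(v)$. Capacity is monotone and subadditive, and the last-exit decomposition reads
\begin{equation}\label{eq:hit}
u_K(x):=\Prob^x(X\text{ visits }K)=\sum_{v\in K}g(x,v)e_K(v).
\end{equation}
Summing over $x\in E$ and using \eqref{eq:gp}, we obtain
\begin{equation}\label{eq:avg}
\sum_{x\in E}m(x)u_K(x)\le C\,m(E)^{2/3}\Cp K,\qquad\text{and in particular}\quad\Cp K\ge c\,m(K)^{1/3}.
\end{equation}
Let $r$ be large. Evaluating \eqref{eq:hit} at a vertex $x$ with $2r\le|x-z|\le3r$ gives the first bound below, and the second follows from it:
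\begin{equation}\label{eq:ball}
\Cp(S\cap B(z,r))\le32\pi r,\qquad u_{S\cap B(z,r)}(x)\le\tfrac12\quad\text{if }|x-z|\ge33r .
\end{equation}

\begin{lemma}[Wiener estimate]\label{le:wiener}
Let $R$ be large and $K\subset S\cap B(z,R/2)$. Started in $B(z,R)$, the walk visits $K$ after leaving $B(z,R)$ and before leaving $B(z,32R)$ with probability at least $\Cp K/(32\pi R)$.

Consequently, let $R_j=32^{-j}R_0$ with $R_J$ large, and let $K\subset S$ be arbitrary. Started in $B(z,R_J)$, the walk avoids $K$ until it leaves $B(z,R_0)$ with probability at most
\[
\exp\Big(-c\sum_{j=1}^J\frac{\Cp(K\cap B(z,R_j/2))}{R_j}\Big).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:green} and \eqref{eq:hit}, we have $u_K\ge\Cp K/(16\pi R)$ at the exit vertex of $B(z,R)$, and $u_K\le\Cp K/(62\pi R)$ outside $B(z,32R)$. Subtracting gives the first claim. The second follows by the Markov property.
\end{proof}

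By \HypO{} and \eqref{eq:avg}, the set $K=S\setminus\Omega$ has capacity comparable to $r$ in $B(\xi,r)$, for $\xi\in\partial\Omega$ and $C_\Omega\eps\le r\le r_\Omega$. So there is $\alpha=\alpha(\Omega)>0$ such that, for $\rho\le r_\Omega$,
\begin{equation}\label{eq:bdry}
\Prob^x\big(X\text{ stays in }\Omega\text{ until it leaves }B(\xi,\rho)\big)\le C_\Omega\Big(\frac{|x-\xi|+\eps}\rho\Big)^\alpha .
\end{equation}
The same bound holds with a cube in place of $\Omega$.

Let $N_r$ be the largest number of times $t_1<t_2<\cdots$ with $X_{t_k}\in\Omega$ such that $X$ leaves $B(X_{t_k},r)$ during each interval $[t_k,t_{k+1}]$. Cover $\Omega$ by balls $B(z,r/100)$. By \eqref{eq:ball}, each time the walk goes from such a ball to the outside of $B(z,33r/100)$, it has probability at least $\frac12$ of never coming back. Hence, for large $r\le1$,
\begin{equation}\label{eq:count}
\Exp N_r\le C_\Omega r^{-3}.
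\end{equation}

The last estimate says that a set of small capacity carries few macroscopic loops.

\begin{lemma}\label{le:loops}
Let $b$ be large and $r\ge b$. Let $v_1,\dots,v_n$ be distinct vertices in a ball of radius $2r$. Let $q_k$ be the probability that the walk from $v_k$ leaves $B(v_k,b)$ and then visits $v_k$, without having visited $v_1,\dots,v_{k-1}$. Then
\[
\sum_kq_k\le C\Big(\frac rb\Big)^3\frac{\Cp\{v_1,\dots,v_n\}}b .
\]
\end{lemma}

\begin{proof}
Split the vertices into $C(r/b)^3$ groups, each contained in a ball $B(z,b/200)$. Discarding the other groups only increases $q_k$, so we may assume that there is one group. Put $R=33b/200$, $v=v_k$, $K=\{v_1,\dots,v_{k-1}\}$ and $K'=K\cup\{v\}$.

By \eqref{eq:ball}, the walk from $v$ leaves $B(z,R)$ before visiting $K$ with probability at most $2(1-u_K(v))$. It leaves $B(z,R)$ before returning to $K'$ with probability at most $2e_{K'}(v)/\cd(v)$. Let $y\notin B(z,4R)$. By time reversal, the probability that the walk from $y$ first enters $K'$ at $v$ equals $\cd(v)/\cd(y)$ times the expected number of visits to $y$, starting from $v$, before returning to $K'$. By \eqref{eq:green}, this is at most $Ce_{K'}(v)/b$. Therefore
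\[
q_k\le Cb^{-1}e_{K'}(v)\big(1-u_K(v)\big).
\]
The symmetry of $g$ gives $\sum_{K'}e_{K'}u_K=\sum_Ke_Ku_{K'}=\Cp K$. This says that $e_{K'}(v)(1-u_K(v))=\Cp K'-\Cp K$, so the sum over $k$ telescopes.
\end{proof}

\section{Loop erasure of a trace of the walk}\label{se:trace}

Let $\delta$ be large in the above sense, and set $h=10\delta$. Let $W^+$ be the union of the open cubes of side $2\delta$ centered at the points of a translate of $3\delta\Zl^3$. Put
\[
A=S\setminus(W^+\cap\Omega).
\]
The cubes are separated by gaps of width $\delta$. This has two consequences.
\begin{itemize}
\item[(A1)] A path with no vertex in $A$, except possibly its ends, has diameter at most $h$.
\item[(A2)] $m(A\cap B(z,r))\ge cr^3$ for all $z\in\R^3$ and $r\ge h$.
\end{itemize}
Start $X$ at a vertex of $\Omega$, and let $Z_0,Z_1,\dots$ be its successive positions in $A$. Then $Z$ is a Markov chain with steps of length at most $h$. It has the same numbers of visits to the vertices of $A$ as $X$, and it leaves $\Omega$ at the same vertex. Let $\tau$ be its exit time from $\Omega$, and set
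\[
\lambda=\LE(Z[0,\tau]).
\]
The aim of this section is to show that $\lambda$ is close in law to the LERW when $h$ is small.

\subsection{Long returns}

\begin{lemma}\label{le:return}
There are universal constants $p,\beta\in(0,\frac12)$ with the following property. Let $r\ge h/\beta$ and let $T$ be a finite stopping time of $Z$. Given $Z[0,T]$, with probability at least $p$ there are times $t'>t\ge T$, before $Z$ next leaves $B(Z_T,r)$, such that
\begin{equation}\label{eq:long}
Z_{t'}\in\LE(Z[0,t]),\qquad|Z_{t'}-Z_t|\ge2\beta r .
\end{equation}
\end{lemma}

\begin{proof}
Put $x=Z_T$ and $s=r/2112$. We take $\beta$ so small that $s\ge4h$. Let
\[
E_0=A\cap B(x,s/4),\qquad E=A\cap B(x,s)\setminus B(x,s/2).
\]
By (A2), both sets have $m$-measure comparable to $s^3$. Let $Z^1$ be the continuation of $Z$ after $T$, and let $Z^2$ be an independent copy of the chain started at some $y\in E_0$. Stop both at their first vertex outside $B(x,32s)$. Define
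\[
N=\sum_{v\in E}\frac{m(v)}{\cd(v)^2}\,\#\{(k,l):Z^1_k=Z^2_l=v\}.
\]
By \eqref{eq:green}, the Green function of the stopped chain from $x$ or $y$ to $v\in E$ is at least $\frac1{10\pi s}-\frac1{62\pi s}$. So $\Exp N\ge cs$. By the Markov property, \eqref{eq:green} and \eqref{eq:gp},
\[
\Exp N^2\le\sum_{v,w\in E}m(v)m(w)\big(g(x,v)+g(x,w)\big)\big(g(y,v)+g(y,w)\big)g(v,w)^2\le Cs^2 .
\]

Let $\Lambda_k$ be the loop erasure of $Z[0,T]$ followed by $Z^1[0,k]$, and let $\Lambda$ be its value when $Z^1$ stops. Suppose that $Z^1_k=Z^2_l$. Let $I_1$ be the smallest index of a vertex of $\Lambda_k$ visited by $Z^1$ from time $k$ on. Let $I_2$ be the same quantity for $Z^2$ from time $l$ on. Given the two pasts, $I_1$ and $I_2$ are independent and have the same law. So $I_2\le I_1$ with conditional probability at least $\frac12$. In that case, by (L1), the vertex of index $I_2$ belongs to $\Lambda$, and $Z^2$ visits $K:=\Lambda\cap B(x,33s)$.

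Let $N'\le N$ count only the pairs $(k,l)$ with $I_2\le I_1$. Then $\Exp N'\ge\frac12\Exp N$, and
\[
\Exp\,u_K(y)\ge\Prob(N'>0)\ge\frac{(\Exp N)^2}{4\Exp N^2}\ge c .
\]
Summing over $y\in E_0$ and using \eqref{eq:avg} gives $\Exp\Cp K\ge cs$. Since $\Cp K\le Cs$, there is a universal $c_1>0$ such that $\Cp K\ge c_1s$ with probability at least $c_1$.

Let $t$ be the time at which $Z^1$ stops. By \eqref{eq:ball}, if $\beta$ is small enough, then $K'=K\setminus B(Z_t,2\beta r)$ has capacity at least $c_1s/2$ on this event. Apply Lemma~\ref{le:wiener} with $R=66s$, so that $32R=r$. With conditional probability at least $c$, the chain visits $K'$ after time $t$ and before leaving $B(x,r)$.
\end{proof}

\subsection{Capacity of the erased path}

Set $R_j=32^{-j}$. For $\kappa>0$, call a self-avoiding sequence $(\lambda_i)$ \emph{$j$-thick} if the following holds. Whenever the sequence leaves $B(\lambda_i,R_j/2)$ after the index $i$, its vertices from $\lambda_i$ up to the first such exit, the exit vertex excluded, have capacity at least $\kappa R_j/j$. Initial segments of a $j$-thick sequence are $j$-thick.

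\begin{lemma}\label{le:thick}
There are universal constants $\kappa,h_0>0$ such that, for $h\le h_0$ and all $j\ge1$ with $R_j\ge\sqrt h$,
\[
\Prob(\lambda\text{ is not $j$-thick})\le C_\Omega e^{-j}.
\]
\end{lemma}

\begin{proof}
Fix an integer $L_0\ge24/p$. Put $L=L_0j$ and $r=R_j/(6L)$. Since $j\le C\log(1/h)$, we have $r\ge h/\beta$ if $h_0$ is small. Let $T_0=0$, and let $T_{k+1}$ be the first time after $T_k$ at which $Z$ leaves $B(Z_{T_k},r)$. Call the stage $[T_k,T_{k+1}]$ \emph{quiet} if it contains no times $t<t'<T_{k+1}$ satisfying \eqref{eq:long}. Let $\mathcal Q$ be the event that $L-1$ consecutive stages are quiet, the first of which starts before $\tau$. By Lemma~\ref{le:return} and \eqref{eq:count},
\begin{equation}\label{eq:quiet}
\Prob(\mathcal Q)\le C_\Omega r^{-3}(1-p)^{L-1}.
\end{equation}

Now condition on a value of $\lambda$ that is not $j$-thick, and let $i_0$ be the first index at which the definition fails. Let $i_{l+1}$ be the first index after $i_l$ at which $\lambda$ leaves $B(\lambda_{i_l},2r)$. Then $|\lambda_{i_{l+1}}-\lambda_{i_l}|\le3r$, and $3Lr=R_j/2$. Hence $i_1,\dots,i_L$ exist, and the $L$ pieces $\{\lambda_i:i_l\le i<i_{l+1}\}$ precede the exit from $B(\lambda_{i_0},R_j/2)$. Each piece therefore has capacity at most $\kappa R_j/j=6\kappa L_0r$.

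Let $\ell_i$ be the loops erased from $Z[0,\tau]$. Apply (L2) and Lemma~\ref{le:loops} with $b=\beta r$ to one piece. The conditional probabilities that $\ell_i$ leaves $B(\lambda_i,\beta r)$, summed over the piece, are at most $C\beta^{-4}L_0\kappa$. Choose $\kappa$ so that this is at most $p/2$. By independence, with conditional probability at least $(1-p/2)^L$,
\begin{equation}\label{eq:small}
\ell_i\subset B(\lambda_i,\beta r)\qquad\text{for all }i_0\le i<i_L .
\end{equation}

We claim that \eqref{eq:small} implies $\mathcal Q$. Let $t_l$ be the time at which the loop $\ell_{i_l}$ starts. Since $|Z_{t_{l+1}}-Z_{t_l}|\ge2r$, each interval $(t_l,t_{l+1}]$ contains one of the times $T_k$. So $(t_0,t_L]$ contains $L-1$ consecutive stages. Suppose that $t<t'$ lie in one of these stages and that $Z_{t'}\in\LE(Z[0,t])$. The time $t$ belongs to a loop $\ell_i$ with $i_0\le i<i_L$, and $Z$ avoids $\lambda_0,\dots,\lambda_{i-1}$ during $[t,\tau]$. By (L1), $Z_{t'}$ is a vertex of $\ell_i$. Thus $|Z_{t'}-Z_t|<2\beta r$, and the stage is quiet. This proves the claim.

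Comparing with \eqref{eq:quiet}, we conclude that
\[
\Prob(\lambda\text{ is not $j$-thick})\le C_\Omega r^{-3}\Big(\frac{1-p}{1-p/2}\Big)^L\le C_\Omega\,j^3\,32^{3j}e^{-12j}\le C_\Omega e^{-j}.\qedhere
\]
\end{proof}

\subsection{Absence of quasi-loops}

We say that $\lambda$ has an \emph{$r$-quasi-loop} if there are indices $i<k<l$ with $|\lambda_i-\lambda_l|\le2h$ and $|\lambda_i-\lambda_k|\ge r$.

\begin{proposition}\label{pr:quasi}
For each $r>0$, the probability that $\lambda$ has an $r$-quasi-loop tends to zero as $h\to0$. The convergence is uniform in the network, the starting vertex and the position of $W^+$.
\end{proposition}

\begin{proof}
We may assume that $\rho:=r/10\le\min(1,r_\Omega)$. Fix $j_0$ with $R_{j_0}\le\rho$. Let $J$ be the largest integer with $R_J\ge\sqrt h$, and take $h$ so small that $J>j_0$ and $2h<R_J$. Call a sequence \emph{thick} if it is $j$-thick for all $j_0<j\le J$. By Lemma~\ref{le:thick}, $\lambda$ is thick except with probability $C_\Omega e^{-j_0}$.

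Let $\mathcal B$ be the event that $Z$, after first coming within $R_{j_0}$ of the complement of $\Omega$, moves a distance at least $4\rho$ from that position before time $\tau$. By \eqref{eq:bdry}, $\Prob(\mathcal B)\le C_\Omega(R_{j_0}/\rho)^\alpha$.

\emph{Step 1: candidate times.} In a self-avoiding sequence, mark the index $0$. After each marked index, mark the first index at which the sequence is at distance at least $\rho$ from the vertex just marked. Write $\Lambda_t=\LE(Z[0,t])$, and let $t^+$ be the first time after $t$ at which $Z$ leaves $B(Z_t,\rho)$. Call $t<\tau$ a \emph{candidate} if the last index of $\Lambda_t$ is marked and $Z$ avoids $\Lambda_t$ during $(t,t^+]$. This is decided at time $t^+$.

If $t$ is a candidate and $t<t'<t^+$, then $\Lambda_{t'}$ extends $\Lambda_t$ by at least one vertex, and all the added vertices lie in $B(Z_t,\rho)$. So $t'$ is not a candidate. The number of candidates is therefore at most $N_\rho$.

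\emph{Step 2: close approaches.} For a candidate $t$, let $\sigma\ge t^+$ be the first time at which $Z$ is within $2h$ of a vertex $x\in\Lambda_t\setminus B(Z_t,8\rho)$. Say that $t$ \emph{fails} if $\Lambda_t$ is thick, $\sigma<\infty$, and the walk avoids $\Lambda_t$ from time $\sigma$ until it leaves $B(x,R_{j_0})$. Here $x$ is chosen by a fixed rule, and the walk is not stopped at $\tau$.

The sequence $\Lambda_t$ continues from $x$ to $Z_t$, which is at distance at least $8\rho$. If it is thick, then $\Cp(\Lambda_t\cap B(x,R_j/2))\ge\kappa R_j/j$ for $j_0<j\le J$. Apply Lemma~\ref{le:wiener} at time $\sigma$, sum over $t$, and use \eqref{eq:count}. We obtain
\[
\Prob(\text{some candidate fails})\le C_\Omega\rho^{-3}\exp\Big(-c\kappa\sum_{j=j_0+1}^J\frac1j\Big).
\]

\emph{Step 3: a quasi-loop forces a failure.} Suppose that $\lambda$ is thick and has an $r$-quasi-loop $i<k<l$, and that $\mathcal B$ does not occur. Let $n$ be the last marked index of $\lambda$ with $n\le k$. Then $|\lambda_n-\lambda_k|<\rho$. We must have $n>i$, since otherwise $\lambda_i$ and $\lambda_k$ would both lie in $B(\lambda_n,\rho)$. Also $|\lambda_n-\lambda_i|\ge9\rho$.

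Let $t$ be the last visit to $\lambda_n$ before $\tau$. Then $\Lambda_t=(\lambda_0,\dots,\lambda_n)$ is thick, and $Z$ avoids it during $(t,\tau]$. In this interval $Z$ visits $\lambda_l$, which is outside $B(Z_t,\rho)$ and within $2h$ of $\lambda_i$. So $t$ is a candidate and $\sigma\le\tau$.

If $t$ does not fail, then $Z$ visits $\Lambda_t$ after $\sigma$ and before leaving $B(x,R_{j_0})$. This visit comes after $\tau$, so $Z_\tau\in B(x,R_{j_0})$. Thus $x$ is within $R_{j_0}$ of the complement of $\Omega$. But $Z$ goes from $x$ to $Z_t$, at distance at least $8\rho$, before time $\tau$. This implies $\mathcal B$, a contradiction.

The probability of an $r$-quasi-loop is therefore at most
\[
C_\Omega\Big(e^{-j_0}+(R_{j_0}/\rho)^\alpha+\rho^{-3}\exp\Big(-c\kappa\sum_{j=j_0+1}^J\frac1j\Big)\Big).
\]
Let $h\to0$, so that $J\to\infty$, and then let $j_0\to\infty$.
\end{proof}

\subsection{Comparison with the full loop erasure}

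Let $\xi$ be the following partial erasure of the stopped walk $X$. Keep the segment up to the first visit to $A$. Then, for each vertex $\lambda_i$ of $\lambda$ except the last, keep the segment from the last visit to $\lambda_i$ up to the next visit to $A$. The result is a path in the network, and its successive vertices in $A$ are exactly those of $\lambda$.

\begin{lemma}[Cao~\cite{Ca}]\label{le:partial}
The path $\LE(\xi)$ has the law of the LERW.
\end{lemma}

\begin{proof}
We include a short proof. Let $U=S\cap\Omega$. Call a path stopped on leaving $U$ \emph{admissible} if it visits each vertex of $A$ at most once. Summing over the erased loops with (L3) gives, for admissible $\omega$,
\[
\Prob(\xi=\omega)=P(\omega)\,\frac{\Delta(U\setminus(\omega\cap A))}{\Delta(U)} .
\]
For each $v\in A\cap U$, multiply row $v$ of $P$ by a variable $t_v\in[0,1]$. Then \eqref{eq:det} becomes an identity between absolutely convergent power series in the $t_v$. The degree of $P(\omega)$ in $t_v$ is the number of visits of $\omega$ to $v$. The determinant $\Delta(U)$ is affine in $t_v$, and setting $t_v=0$ removes $v$ from $U$.

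Discard all monomials divisible by some $t_v^2$. The right side of \eqref{eq:det} is unchanged. The left side becomes the sum of $P(\omega)\Delta(U\setminus(\omega\cap A))$ over admissible $\omega$ with $\LE(\omega)=\gamma$. Setting all $t_v=1$ and dividing by $\Delta(U)$ proves the claim.
\end{proof}

\begin{corollary}\label{co:close}
The Prokhorov distance between the law of the LERW and that of $\lambda$ tends to zero as $h\to0$, with the same uniformity as in Proposition~\ref{pr:quasi}.
\end{corollary}

\begin{proof}
Let $r\ge2h$, and suppose that $\lambda$ has no $r$-quasi-loop. By (A1), $d(\xi,\lambda)\le h$. Each $\xi_t$ is within $h$ of $\lambda_{k(t)}$, the last vertex of $A$ visited by $\xi$ up to time $t$; we take $k(t)=0$ if there is none. If $\xi_t=\xi_{t'}$ with $t<t'$, then $|\lambda_{k(t)}-\lambda_{k(t')}|\le2h$. So all $\lambda_k$ with $k(t)\le k\le k(t')$ are within $r$ of $\lambda_{k(t)}$, and $\xi[t,t']$ stays within $r+2h$ of $\xi_t$. Hence $d(\LE(\xi),\xi)\le r+2h$, and $d(\LE(\xi),\lambda)\le r+3h$. We conclude with Proposition~\ref{pr:quasi} and Lemma~\ref{le:partial}.
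\end{proof}

\section{Universality}\label{se:univ}

\subsection{Hybrid networks}

Take two networks, with meshes $S$ and $S'$ of size $\eps$ and defect at most $\theta$. Take starting vertices $x\in S$ and $x'\in S'$ within $\eps$ of $a$. Partition $\R^3$ into half-open cubes of side $\delta$ centered at the points of $a+\delta\Zl^3$. Color the cubes with the $27$ classes of $\Zl^3$ modulo $3$.

For $0\le i\le27$, the mesh $S^i$ consists of the points of $S'$ in the cubes of the first $i$ colors and the points of $S$ in the other cubes. Every point of a cube is within $2\eps$ of the center of a closed ball of radius $\eps$ contained in that cube. So $S^i$ is a mesh of size $3\eps$.

Equip $S^i$ with the weights \eqref{eq:hodge} of its own Voronoi diagram. If an edge joins two points taken from the same original network and is an edge of that network, use the factor $\theta_{xy}$ of that network. Otherwise use $\theta_{xy}=0$. Start the walk at $x$ until the cube centered at $a$ has been replaced, and at $x'$ afterwards. The hybrids $0$ and $27$ are the two original networks.

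Fix $i\ge1$, and let $W$ be the union of the cubes of color $i$. Let $W^+$ be the union of the concentric open cubes of side $2\delta$, and $W^0$ that of the concentric closed cubes of side $3\delta/2$. A cell in a mesh of size $3\eps$ is determined by the vertices within $6\eps$ of its site. So the hybrids $i-1$ and $i$ have the same transition probabilities from all vertices at distance more than $6\eps$ from $W$. Let $Z$ and $Z'$ be the chains of Section~\ref{se:trace} for these two hybrids and this set $W^+$. Inside $\Omega$, they have the same state space. We identify all vertices outside $\Omega$ with one absorbing state~$\dagger$.

\begin{lemma}[Replacement]\label{le:rep}
For fixed $\delta$, the total variation distance between the laws of the whole trajectories $Z$ and $Z'$ tends to zero as $\eps,\theta\to0$, uniformly in the two networks.
\end{lemma}

\begin{proof}
\emph{Step 1: one passage through a cube.} Let $y$ and $y'$ be vertices of the two hybrids in $W^0\cap\Omega$, with $|y-y'|\le2\eps$. We show that the laws of the first state outside $W^+\cap\Omega$, for the walks from $y$ and $y'$, become uniformly close in total variation.

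If not, there are networks with $\eps_n,\theta_n\to0$, vertices $y_n,y_n'$, and sets of states $\Gamma_n$, such that $|u_n(y_n)-u_n'(y_n')|$ is bounded below. Here $u_n$ and $u_n'$ are the probabilities of leaving through $\Gamma_n$ in the two hybrids. Passing to complements, we may assume that $\dagger\notin\Gamma_n$. Passing to a subsequence, we may assume that $y_n$ and $y_n'$ converge to a point $y$ of one cube $Q$ of $W^+$. By Lemma~\ref{le:comp}, we may also assume that $u_n\to u$ and $u_n'\to u'$ locally uniformly in $O=Q\cap\Omega$, with harmonic limits.

Let $\xi\in\partial O$. If $\xi\in\partial Q$, the two hybrids agree in $B(\xi,\delta/4)$, and we can run the two walks together until they leave this ball. Estimate \eqref{eq:bdry} for the cube gives
\[
|u_n(z)-u_n'(z)|\le C\Big(\frac{|z-\xi|+\eps_n}\delta\Big)^\alpha
\]
at vertices $z$ near $\xi$. Otherwise $\xi\in\partial\Omega\cap Q$. Choose $\rho\le r_\Omega$ with $B(\xi,\rho)\subset Q$. Since $\dagger\notin\Gamma_n$, estimate \eqref{eq:bdry} bounds both $u_n(z)$ and $u_n'(z)$ by $C_\Omega((|z-\xi|+\eps_n)/\rho)^\alpha$.

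Thus $u-u'$ tends to zero at every point of $\partial O$, and $u=u'$ by the maximum principle. If $y\in O$, then $u_n(y_n)-u_n'(y_n')\to0$. If $y\in\partial\Omega$, then both terms tend to zero. In either case we have a contradiction.

\emph{Step 2: coupling.} The starting vertices either coincide, or both lie in $W^0$ within $2\eps$ of each other. While the two walks are at a common vertex outside $W^0$, move them together. When they are in $W^0\cap\Omega$, couple optimally their next states outside $W^+\cap\Omega$. If these states agree, continue in the same way. No state of $Z$ or $Z'$ is recorded during such a passage, except the final one. So $Z=Z'$ unless one of these couplings fails.

Every passage except possibly the last moves the walk by at least $\delta/4$. By \eqref{eq:count}, the expected number of passages is bounded in terms of $\delta$ and $\Omega$. Step~1 completes the proof.
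\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

Let $\rho>0$. Choose $\delta$ so small that the distance in Corollary~\ref{co:close} is at most $\rho$, that $h\le\rho$, and that $B(a,3h)\subset\Omega$. Then take $\eps$ and $\theta\le\theta_0$ so small that $\delta$ is large for meshes of size $3\eps$, and that the distance in Lemma~\ref{le:rep} is at most $\rho$ for each color.

When $Z=Z'$, their loop erasures can differ only in the last vertex, so they are at distance at most $2h$. The laws of these loop erasures are therefore within $2\rho$ for $d_{\rm P}$. Applying Corollary~\ref{co:close} to both hybrids, we see that the LERW laws of two consecutive hybrids are within $4\rho$. Hence the LERW laws of the two original networks are within $108\rho$.

A mesh of size $\eps$ is also a mesh of any greater size, so we may assume that $|x_n-a|\le\eps_n$. The bound just proved shows that every sequence in the theorem has Cauchy laws, and that any two such sequences have the same limit. \qed

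\section{M\"obius covariance}\label{se:mob}

We prove Theorem~\ref{th:mob}. Hypothesis \HypO{} is preserved by $\varphi$. A similarity maps networks to networks, up to a constant factor in the weights, so for similarities the result follows from Theorem~\ref{th:main}. By the chain rule, it remains to treat the inversion $\iota(x)=x/|x|^2$ when $0\notin\overline\Omega$. Its dilation factor is $|x|^{-2}$.

Choose a shell $\Sigma=\{1/R<|x|<R\}$ containing $\overline\Omega$. Let $S=\eps\Zl^3$, with defect zero, and put
\[
S'=\iota(S\cap\Sigma)\cup(S\setminus\Sigma).
\]
This is a mesh of size $O(\eps)$. Let $x\in S\cap\Omega$. A point $q$ belongs to $V_x$ exactly when the open ball with center $q$ and radius $|q-x|$ contains no vertex. If $|q-x|=O(\eps)$ and $\eps$ is small, this ball lies in $\Sigma$. The inversion maps it onto a ball whose boundary passes through $\iota x$ and whose center is
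\[
T_x(q)=\frac q{2q\cdot x-|x|^2}.
\]
The same reasoning applies from $S'$ to $S$. So $T_x$ maps $V_x$ onto the cell of $\iota x$ in $S'$, and it maps the face dual to $xy$ onto the face dual to $\iota x\,\iota y$. On $V_x$,
\[
DT_x=|x|^{-2}\Big(I-2\frac{xx^{\top}}{|x|^2}\Big)+O(\eps).
\]
Face areas are thus multiplied by $|x|^{-4}(1+O(\eps))$. Since $|\iota x-\iota y|=|x-y|/(|x||y|)$, the Voronoi weight of the edge $\iota x\,\iota y$ is
\begin{equation}\label{eq:inv}
\frac{\cd(x,y)}{|x||y|}\big(1+O(\eps)\big).
\end{equation}

The function $H_\eps=4\pi g(0,\cdot)$ on $S$ is positive and harmonic away from $0$. By Proposition~\ref{pr:green}, it converges to $1/|x|$ uniformly on $\Sigma$. Give each edge $\iota x\,\iota y$ of $S'$ with $x\in\Omega$ the weight $\cd(x,y)H_\eps(x)H_\eps(y)$, and keep the Voronoi weights elsewhere. By \eqref{eq:inv}, this is a network whose defect tends to zero. By Theorem~\ref{th:main}, its LERW in $\iota(\Omega)$ from $\iota x_\eps$ converges to $\Law_{\iota(\Omega),\iota a}$ whenever $x_\eps\to a$.

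Since $H_\eps$ is harmonic in $\Omega$, the transition probability from $\iota x$ to $\iota y$ in this network is $P(x,y)H_\eps(y)/H_\eps(x)$. Its stopped walk is therefore the image under $\iota$ of the simple random walk, weighted by the ratio of the values of $H_\eps$ at its last and first vertices. Loop erasure preserves these two vertices and commutes with $\iota$. The weight converges uniformly to $|a|/|\gamma(1)|$, which is continuous in $\gamma$ and bounded for curves in $\Sigma$. Finally, $\iota$ commutes with polygonal interpolation up to an error $O(\eps)$. Letting $\eps\to0$ proves the formula. \qed

\section{Conclusions}

We have shown that three-dimensional LERW has one scaling limit on all Voronoi meshes, and that this limit is M\"obius covariant. The geometry of the meshes enters only through the stability bound \eqref{eq:pyr}, the commutator estimate of Lemma~\ref{le:com}, and the fact that two Voronoi meshes can be glued by taking a union of points. The dimension enters mainly through the square integrability of the Green function, which is what makes two walks meet in Lemma~\ref{le:return}.

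The argument gives no rate of convergence and does not address the natural parametrization. It also does not cover orthogonal tilings that are not Voronoi meshes, such as those of sphere packings with unequal radii, for which \eqref{eq:pyr} may fail and gluing is less direct. These questions, and the convergence of the whole uniform spanning tree on Voronoi meshes, are left for future work.

\end{document}
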